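\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,fullpage}

\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CK}{\mathcal{K}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{con}[thm]{Condition}
\numberwithin{equation}{section}

\title[Delocalization in two dimensions]{Delocalization for non-Hermitian random band matrices of fixed bandwidth in two and more dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a complex Gaussian non-Hermitian band matrix on $(\Z/L\Z)^d$, $d\geq2$, with a variance profile such as $w(x)=e^{-|x|}$, is not localized in the bulk of its spectrum once the bandwidth $b$ exceeds a constant independent of $L$. For $d=2$, the size of the resolvent at distance $r$, relative to the diagonal, is bounded below on average by $r^{-\epsilon}$, where $\epsilon\to0$ as $b\to\infty$. For $d\geq3$ there is no decay. In both cases the joint inverse participation ratio of the left and right eigenvectors tends to zero for all but a vanishing fraction of the bulk eigenvalues. For small $b$ the resolvent decays exponentially. Hence these matrices have an Anderson transition already in two dimensions, in agreement with the theory of Gade and Wegner. The proof reduces the problem to the Kosterlitz--Thouless phase of the plane rotator.
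\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the spatial decay of the resolvent and the eigenvectors of a non-Hermitian random band matrix. Let $M$ be a matrix with independent centered entries, indexed by the $n=L^d$ points of a $d$-dimensional torus, and let the variance of $m_{ij}$ be proportional to $w((i-j)/b)$. We call $w$ the variance profile and $b$ the bandwidth. Write $R_z(M)=(zI-M)^{-1}$. Following \cite{AM}, one says that $M$ is localized at $z$ if
\begin{align}\label{eqn: localization}
\E|R_z(M)_{ij}|^{s}\leq Ce^{-c|i-j|}
\end{align}
for some $s,c,C>0$ which do not depend on $L$.

The limiting spectral measure does not depend on the geometry of the band. The circular law was proved for some sublinear bandwidths in \cite{JJLO}, for several one-dimensional models with any $b\to\infty$ in \cite{Han1}, and for all doubly stochastic profiles with vanishing entries, under a regularity condition on the entry law, in \cite{HS}. The geometry is visible in the fluctuations. Jana \cite{Jana} showed that for $d=1$ the linear eigenvalue statistics have variance of order $n/b$, whereas their variance is bounded for full matrices \cite{RS}. A transition at $b\asymp\sqrt n$ was found for characteristic polynomials in \cite{SS1,SS2}. Recently, Han \cite{Han2} described this transition for Gaussian block tridiagonal matrices: the eigenvectors are localized on the scale $b^2$, and the local statistics pass from Poisson to Ginibre through an explicit critical family. In particular, that one-dimensional model is localized at every fixed bandwidth.

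This leads to the question whether a \emph{fixed} bandwidth can destroy localization when $d\geq2$. For Hermitian band matrices and $d=2$, scaling theory predicts that it cannot \cite{AALR}, and the delocalization theorem of \cite{DYYY} assumes $b\geq L^c$. For non-Hermitian matrices the opposite is expected. The Hermitization of $M-zI$ has a chiral symmetry, and Gade and Wegner \cite{GW,Gade} found that in the chiral classes the localizing corrections vanish at zero energy to all orders of perturbation theory. One therefore expects a delocalized phase in two dimensions, which gives way to a localized one at strong disorder \cite{KOPM,LXKOS}. We know of no earlier proof of this prediction.

Our main result establishes both phases in every dimension $d\geq2$. The idea is as follows. The $i$th column of $R_z(M)$ spans the kernel of the matrix obtained by deleting the $i$th row of $zI-M$. If \eqref{eqn: localization} holds, this line shows approximately where the deleted row was. We prove that for large $b$ it does not.

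The proof has two parts. First, the law of the kernel depends on each row only through a few conditional moments. For this reason nearby rows can be exchanged with positive probability, although their laws are almost mutually singular. This turns the problem into that of locating one extra particle in a randomly perturbed lattice. Second, we show that the extra particle cannot be located when an associated plane rotator model is at low temperature. In two dimensions this step uses the theorem of Fr\"ohlich and Spencer \cite{FS}.

Several ingredients have precedents. Kac--Rice formulas for non-Hermitian eigenvectors appear in \cite{Fyo,Han2}, and the multilinear dependence of expected zero sets on independent holomorphic equations is classical; see \cite{SZ}. The detection of a missing point in a perturbed lattice was studied by Peres and Sly \cite{PS}. Garban and Sep\'ulveda \cite{GSe} related another reconstruction problem to the Kosterlitz--Thouless transition.

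Section \ref{sec: prelim} fixes the notation and Section \ref{sec: main} states the results. In Section \ref{sec: proof} we deduce them from a comparison of kernels, Proposition \ref{prop: move}, which is proved in Section \ref{sec: move}. Appendix \ref{app: rotator} treats the plane rotator with random couplings, and Appendix \ref{app: quoted} states the theorems that we quote.

\section{Preliminaries and notations}\label{sec: prelim}

Matrices are indexed by $\Lambda=(\Z/L\Z)^d$, and $n=L^d$. We use the following notation.
\begin{align*}
&|x|,\ |i-j|:=\text{the sup norm on $\R^d$ and the induced distance on $\Lambda$}\\
&\D_\rho:=\{z\in\C:|z|\leq\rho\}\\
&e_i:=\text{the $i$th coordinate vector (row or column)}\\
&R_{ij}:=\text{the $(i,j)$ entry of $R_z(M)$}\\
&y_i:=\text{the $i$th row of $zI-M$}\\
&V_I:=\{\psi\in\C^n:y_l\psi=0\text{ for all }l\notin I\}=\operatorname{span}\{R_z(M)e_i:i\in I\},\qquad V_i:=V_{\{i\}}\\
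&|y|_\Sigma^2:=y\Sigma^{-1}y^*\ \text{ for a row vector $y$ and a positive definite matrix $\Sigma$}\\
&\gamma(a,\Sigma):=\text{the Gaussian density }\pi^{-n}(\det\Sigma)^{-1}\exp(-|y-a|_\Sigma^2)\text{ on }\C^n.
\end{align*}

\begin{dfn}[Band matrix with a variance profile]\label{defn: band}
Let $w:\R^d\to(0,\infty)$ and $b>0$ be such that $c_b:=\sum_{x\in\Z^d}w(x/b)$ is finite, and let $\xi_{ij}$ be i.i.d. random variables. The periodic band matrix $M$ of bandwidth $b$ has entries
\begin{align*}
m_{ij}=\sqrt{s_{ij}}\,\xi_{ij},\qquad s_{ij}=\frac1{c_b}\sum_{x\equiv i-j\ (\mathrm{mod}\ L)}w(x/b).
\end{align*}
The matrix $(s_{ij})$ is doubly stochastic. We put $\Sigma_i=\operatorname{diag}(s_{ij}:j\in\Lambda)$ and $Q_i(\psi)=\sum_js_{ij}|\psi_j|^2$.
\end{dfn}

\begin{dfn}[Plane rotator]\label{defn: rotator}
Let $\CB$ be a finite box in $\Z^d$, with a coupling $\beta_e\geq0$ on each nearest-neighbor edge $e$. For $\sigma\in\Z^{\CB}$ put
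\begin{align*}
Z(\sigma)=\int\exp\Big(\mathrm{i}\,\sigma\cdot\omega+\sum_{e=\{v,v'\}}\beta_e\cos(\omega_v-\omega_{v'})\Big)\prod_{v\in\CB}\frac{d\omega_v}{2\pi}\geq0,
\qquad f(u,u')=\frac{Z(e_u-e_{u'})}{Z(0)}.
\end{align*}
We write $f_{\CB,\beta}$ for $f$ when all couplings equal $\beta$.
\end{dfn}

We shall use three properties of this model. The first two are verified in Appendix \ref{app: rotator}.
\begin{enumerate}[(R1)]
\item (Ginibre \cite{Gin}.) $Z(0)^2\,\partial f/\partial\beta_e$ is a power series in the couplings with nonnegative coefficients. In particular, $f$ is nondecreasing in each coupling. Moreover, $f(u,u')\geq f(u,v)f(v,u')$.
\item $Z(\sigma)^2Z(\sigma')^2\leq Z(\sigma+\sigma')Z(\sigma-\sigma')Z(0)^2$. For Gaussian measures on lattices this inequality is due to Regev and Stephens-Davidowitz \cite{RSD}.
\item (Lieb \cite{Lieb}, Rivasseau \cite{Riv}.) Suppose $\tilde f$ is obtained from $f$ by increasing the couplings on some edges with both ends in a set $U$. Then $\tilde f(u,u')\leq\sum_{v\in U}f(u,v)\tilde f(v,u')$ for all $u\in\CB$ and $u'\in U$.
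\end{enumerate}

\section{Main result}\label{sec: main}

\begin{con}\label{con: main}
$M$ is the matrix of Definition \ref{defn: band} in dimension $d\geq2$, and
\begin{enumerate}[(i)]
\item the $\xi_{ij}$ are standard complex Gaussian variables;
\item $w$ is even and integrable, and $|\log w(x)-\log w(x')|\leq K|x-x'|$ for some constant $K$.
\end{enumerate}
\end{con}

The basic example is $w(x)=e^{-|x|}$. Under this condition the rows $y_i$ are independent with laws $\gamma(ze_i,\Sigma_i)$, and
\begin{align}\label{eqn: comparable}
\Sigma_j\leq e^{K|i-j|/b}\,\Sigma_i\qquad\text{for all }i,j\in\Lambda.
\end{align}

\begin{thm}\label{thm: main}
Assume Condition \ref{con: main} and fix $\rho<1$. Let $\epsilon\in(0,1]$ if $d=2$, and let $\epsilon=0$ if $d\geq3$. Put $\theta=1/(8d+2)$. There is $b_0=b_0(d,w,\rho,\epsilon)$ such that, for every fixed $b\geq b_0$, there are $c,C>0$ with the following property. For every integer $r\geq3$, all $L\geq L_0(r)$, all $z\in\D_\rho$ and all $i\in\Lambda$,
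\begin{align}
\Pb\Big(\frac1{r^d}\sum_{j:|j-i|\leq r}|R_{ji}|^2\leq t\,|R_{ii}|^2\Big)&\leq C(r^\epsilon t)^\theta&&\text{for all }t>0,\label{eqn: average}\\
\Pb\big(|R_{ji}|\geq|R_{ii}|\big)&\geq c\,r^{-\epsilon}&&\text{whenever }|j-i|\leq r,\label{eqn: p oint}\\
\max_{j:|j-i|=r}\E\min\Big\{1,\Big|\frac{R_{ij}R_{ji}}{R_{ii}R_{jj}}\Big|\Big\}&\geq c\,r^{-A}.\label{eqn: invariant}
\end{align}
Here $A$ depends only on $d$, while $c$, $C$ and $L_0(r)$ may depend on $d,w,\rho,\epsilon,b$.
\end{thm}

The essential point is that $b$ stays fixed while $L$ and $r$ tend to infinity. In particular, \eqref{eqn: localization} fails at every point of $\D_\rho$, as the first part of the next corollary shows.

\begin{cor}\label{cor: eigenvectors}
Assume Condition \ref{con: main}, fix $\rho<1$ and $b\geq b_0$, and let $L\to\infty$.
\begin{enumerate}[(i)]
\item For every $z\in\D_\rho$, we have $\|R_z(M)e_i\|_2\to\infty$ in probability.
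\item Let $\phi^\lambda$ and $\psi^\lambda$ be left and right unit eigenvectors for the eigenvalue $\lambda$ of $M$. Then
\begin{align*}
\frac1n\,\E\sum_{\lambda\in\D_\rho}\ \sum_{i\in\Lambda}|\phi^\lambda_i|^2|\psi^\lambda_i|^2\longrightarrow0.
\end{align*}
\end{enumerate}
\end{cor}

Part (i) says that the analogue of the Simon--Wolff criterion for localization \cite{SW} fails with probability tending to one. For a normal matrix, the inner sum in (ii) is the usual inverse participation ratio. By \cite{HS}, the outer sum has approximately $\rho^2n$ terms when $b$ is large.

The bandwidth cannot be arbitrary, as a standard fractional moment argument shows.

\begin{prop}\label{prop: small b}
Assume Condition \ref{con: main} and that $w$ decays exponentially. There is $b_1>0$ such that, for $b\leq b_1$ and all $L,z,i,j$,
\begin{align*}
\E|R_{ji}|^{1/2}\leq4\,\E|R_{ji}/R_{ii}|^{1/2}\leq4e^{-|i-j|}.
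\end{align*}
\end{prop}

We add some comments on these statements.
\begin{enumerate}[(I)]
\item For $b\leq b_1$, each of \eqref{eqn: average}, \eqref{eqn: p oint} and \eqref{eqn: invariant} is false. Thus the profile $e^{-|x|}$ exhibits an Anderson transition as $b$ varies, in every dimension $d\geq2$.

\item One can spoil the decay of a resolvent simply by conjugating a localized matrix with a diagonal one, as an imaginary gauge field does \cite{HN}. The ratio in \eqref{eqn: invariant} is unchanged when the rows and columns of $zI-M$ are multiplied by arbitrary nonzero numbers. Hence the theorem does not describe an effect of this kind.

\item The Hermitian matrix $\left(\begin{smallmatrix}0&M-zI\\(M-zI)^*&0\end{smallmatrix}\right)$ is a band matrix of the chiral unitary class. The nonzero blocks of its inverse are $-R_z(M)$ and its adjoint. The theorem therefore shows that it is not localized at zero energy, which is the original prediction of \cite{GW,Gade}.

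\item The proof needs Gaussian entries and the bound \eqref{eqn: comparable}, so compactly supported profiles are not covered. We also make no claim about local eigenvalue statistics, or about the flatness of a right eigenvector on its own.
\end{enumerate}

\section{Proof of Theorem \ref{thm: main}}\label{sec: proof}

In this section the constants may depend on $b$, and we assume $b\geq K$. The theorem rests on the following comparison.

\begin{prop}\label{prop: move}
In the setting of Theorem \ref{thm: main}, let $b\geq b_0$, $L\geq L_0(r)$ and $z\in\D_\rho$. Let $I,I'\subset\Lambda$ have $k\in\{1,2\}$ elements each, with $I\setminus I'=\{i\}$, $I'\setminus I=\{j\}$ and $|i-j|\leq r$. Then, for every Borel set $E$ of $k$-dimensional subspaces of $\C^n$,
\begin{align}\label{eqn: move}
\Pb(V_I\in E)\leq C\big(r^\epsilon\,\Pb(V_{I'}\in E)\big)^\theta.
\end{align}
\end{prop}

We describe a set of lines by a condition on a spanning vector $\psi$. We shall use the invariance of the law of $M$ under translations and point reflections of $\Lambda$. Note also that the rows $y_i$, $i\in I$, are independent of $V_I$. For a deterministic vector $\psi$,
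\begin{align}\label{eqn: row on vector}
y_i\psi\ \text{ is complex Gaussian with variance $Q_i(\psi)$, and }\ |\E\,y_i\psi|^2\leq|\psi_i|^2\leq CQ_i(\psi).
\end{align}

\subsection{Proof of \eqref{eqn: average} and \eqref{eqn: p oint}}
Let $E_j$ be the set of lines with $\sum_{|l-j|\leq r}|\psi_l|^2\leq tr^d|\psi_j|^2$, and let $D$ be a cube of $r^d$ sites containing $i$. If $V_i\in E_j$ and $j\in D$, then $|\psi_j|^2\geq(tr^d)^{-1}\sum_{l\in D}|\psi_l|^2$. The last sum is almost surely positive, so this happens for at most $tr^d$ indices $j\in D$. Hence $\Pb(V_i\in E_j)\leq t$ for some $j\in D$. By translation invariance and \eqref{eqn: move},
\begin{align*}
\Pb(V_i\in E_i)=\Pb(V_j\in E_j)\leq C(r^\epsilon t)^\theta,
\end{align*}
which is \eqref{eqn: average}.

Next let $p=\Pb(|R_{ji}|\geq|R_{ii}|)$ and $E=\{|\psi_j|<|\psi_i|\}$. Then $\Pb(V_i\in E)=1-p$, and the reflection exchanging $i$ and $j$ gives $\Pb(V_j\in E)\leq p$. Thus $1-p\leq C(r^\epsilon p)^\theta$, which implies \eqref{eqn: p oint}.

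\subsection{Proof of \eqref{eqn: invariant}}
Let $V$ be a two-dimensional subspace. The positive definite Hermitian forms on $V$, taken up to scalar multiples, form the hyperbolic space $\mathbb H^3$. The distance between the restrictions of $Q_i$ and $Q_j$ is
\begin{align*}
\Delta_V(i,j)=\frac12\log\frac{\max_{V\setminus0}Q_i/Q_j}{\min_{V\setminus0}Q_i/Q_j}.
\end{align*}
By \eqref{eqn: comparable}, $\Delta_V(i,j)\leq|i-j|$.

Take a two-dimensional lattice square of side $r$. Divide its boundary into three paths: the bottom side, the left side, and the union of the other two sides. Their images under $i\mapsto Q_i|_V$, interpolated by geodesics, are curves of length at most $2r$. By Lemma \ref{lem: hyperbolic}, some point of $\mathbb H^3$ is within $A_0\log r$ of the image of a site on each path, where $A_0$ is an absolute constant. If the third site lies on the top side, it is at distance $r$ from the first. Otherwise it is at distance $r$ from the second. Hence \emph{every} $V$ belongs to one of the sets
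\begin{align*}
E_{ij}=\{V:\Delta_V(i,j)\leq2A_0\log r\},
\end{align*}
where $i,j$ are boundary sites with $|i-j|=r$.

Let $I$ consist of two interior sites of the square. For one of the above pairs, $\Pb(V_I\in E_{ij})\geq(4r)^{-2}$. Applying \eqref{eqn: move} twice gives
\begin{align}\label{eqn: close forms}
\Pb(V_{\{i,j\}}\in E_{ij})\geq c\,r^{-3/\theta^2}.
\end{align}

Almost surely $V=V_{\{i,j\}}$ has a basis $\psi,\psi'$ with $(\psi_i,\psi_j)=(1,0)$ and $(\psi_i',\psi_j')=(0,1)$. Then
\begin{align*}
\begin{pmatrix}R_{ii}&R_{ij}\\R_{ji}&R_{jj}\end{pmatrix}=\begin{pmatrix}y_i\psi&y_i\psi'\\y_j\psi&y_j\psi'\end{pmatrix}^{-1}.
\end{align*}
Condition on $V$. By \eqref{eqn: row on vector}, with probability at least $1/2$ the moduli of all four variables on the right are comparable to their standard deviations. In that case
\begin{align*}
\Big|\frac{R_{ij}R_{ji}}{R_{ii}R_{jj}}\Big|=\Big|\frac{(y_i\psi')(y_j\psi)}{(y_i\psi)(y_j\psi')}\Big|\geq c\Big(\frac{Q_i(\psi')Q_j(\psi)}{Q_i(\psi)Q_j(\psi')}\Big)^{1/2}\geq c\,e^{-\Delta_V(i,j)}.
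\end{align*}
Together with \eqref{eqn: close forms} and translation invariance, this proves \eqref{eqn: invariant} with $A=2A_0+3/\theta^2$.

\subsection{Proof of Corollary \ref{cor: eigenvectors}}
Fix $\delta>0$ and let $E_j=\{Q_j(\psi)\geq\delta\|\psi\|_2^2\}$. Since $\sum_jQ_j(\psi)=\|\psi\|_2^2$, a line belongs to at most $1/\delta$ of these sets. The argument for \eqref{eqn: average} gives
\begin{align*}
\limsup_{L\to\infty}\Pb(V_i\in E_i)\leq C(r^{\epsilon-d}/\delta)^\theta
\end{align*}
for every $r\geq3$. So if $\psi(z)$ is a unit vector spanning $V_i$, then $Q_i(\psi(z))\to0$ in probability, and hence also $\psi_i(z)\to0$. As $\|R_z(M)e_i\|_2=1/|y_i\psi(z)|$, part (i) follows from \eqref{eqn: row on vector}.

For (ii) we use spectral averaging; compare \cite{SW,Han2}. Fix all entries except $m_{ii}$. Let $M^{(i)}$ be $M$ without row and column $i$, and put
\begin{align*}
h(z)=z-\sum_{l,l'\neq i}m_{il}\,R_z(M^{(i)})_{ll'}\,m_{l'i}.
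\end{align*}
The spectrum of $M$ is almost surely simple. An eigenvalue with $\phi_i^\lambda\psi_i^\lambda\neq0$ is then not an eigenvalue of $M^{(i)}$. It solves $h(\lambda)=m_{ii}$, and $\psi^\lambda$ is a multiple of $\psi(\lambda)$. Differentiating $h$, with $\phi^\lambda$ regarded as a row, we get
\begin{align*}
h'(\lambda)=\frac{\phi^\lambda\psi^\lambda}{\phi_i^\lambda\psi_i^\lambda},\qquad\text{so that}\qquad|\phi_i^\lambda\psi_i^\lambda|^2\leq|h'(\lambda)|^{-2}.
\end{align*}
The density of $m_{ii}$ is at most $C$, and $\psi(z)$ does not depend on $m_{ii}$. The change of variables $m_{ii}=h(z)$ therefore gives
\begin{align*}
\E\sum_{\lambda\in\D_\rho}|\phi_i^\lambda\psi_i^\lambda|^2\,\mathbf 1_{\{|\psi_i^\lambda|^2>\delta\}}\leq C\int_{\D_\rho}\Pb(|\psi_i(z)|^2>\delta)\,d^2z.
\end{align*}
The right side does not depend on $i$ and tends to zero. For each $\lambda$, the sites with $|\psi_i^\lambda|^2\leq\delta$ contribute at most $\delta$ to the inner sum in (ii). Since $\delta$ is arbitrary, (ii) follows.

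\subsection{Proof of Proposition \ref{prop: small b}}
This is the argument of \cite{AM}. For small $b$ we have $s_{ii}\geq1/2$ and $4\sum_{l\neq i}s_{li}^{1/4}e^{|l-i|}\leq1$, uniformly in $L$. We prove the claim for the resolvent $R^U$ of every principal submatrix, by induction on the size of its index set $U$. For $j\neq i$,
\begin{align*}
R^U_{ji}/R^U_{ii}=\sum_{l\in U\setminus\{i\}}R_{jl}^{U\setminus\{i\}}m_{li}.
\end{align*}
The two factors in each term are independent. Hence
\begin{align*}
\E|R^U_{ji}/R^U_{ii}|^{1/2}\leq4\sum_{l\neq i}s_{li}^{1/4}e^{-|l-j|}\leq e^{-|i-j|}.
\end{align*}
The ratio does not depend on $m_{ii}$, and $R^U_{ii}=(\zeta-m_{ii})^{-1}$ with $\zeta$ independent of $m_{ii}$. Since $\E|\zeta-m_{ii}|^{-1/2}\leq4$ for every $\zeta\in\C$, the other inequality follows, also for $j=i$.

\section{Moving the deleted row}\label{sec: move}

We now prove Proposition \ref{prop: move}. Fix $k\in\{1,2\}$. In this section, constants do not depend on $b$ unless they are written as $C_b$.

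\subsection{Signed laws for the rows}
Let $\mu$ be a finite real linear combination of Gaussian densities on $\C^n$. Write $\mu\succeq0$ if
\begin{align}\label{eqn: order}
\int_W|F(y)|^2\mu(y)\,dy\geq0
\end{align}
for every linear subspace $W$ of codimension $k$ and every holomorphic polynomial $F$ which is homogeneous of degree $k$. Write $\mu\succeq\mu'$ if $\mu-\mu'\succeq0$. We call $\mu$ \emph{admissible} if $\mu\succeq0$ and $\int_{\C^n}\mu=1$. An admissible density may take negative values.

Let $\CK(\mu_1,\ldots,\mu_{n-k})$ be the image of the signed measure $\mu_1\otimes\cdots\otimes\mu_{n-k}$ under the map which sends $n-k$ rows to their common kernel. It is symmetric and multilinear in the $\mu_l$.

\begin{lem}\label{lem: positivity}
If all $\mu_l\succeq0$, then $\CK(\mu_1,\ldots,\mu_{n-k})$ is a nonnegative measure. In particular, it is a probability measure when all the $\mu_l$ are admissible.
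\end{lem}

\begin{proof}
Almost every $(n-k)\times n$ matrix can be written uniquely as $Y=G\,(I\ \,X)$, with $G$ square and invertible and $X$ of size $(n-k)\times k$. We have $dY=|\det G|^{2k}\,dG\,dX$. The matrix $X$ determines both the kernel and the row space $W$, and the rows of $G$ are linear coordinates on $W$ of the rows of $Y$. The density of $X$ is therefore a positive multiple of
\begin{align*}
\int_{W^{n-k}}\big|(\det G)^k\big|^2\prod_l\mu_l(y_l)\,dy_l.
\end{align*}
The polynomial $(\det G)^k$ is homogeneous of degree $k$ in each row. So this integral is a value of the tensor product of the positive semidefinite Hermitian forms \eqref{eqn: order}, and it is nonnegative.
\end{proof}

The order $\succeq$ is useful because it allows comparisons that do not depend on the dimension.

\begin{lem}\label{lem: comparison}
\begin{enumerate}[(a)]
\item If $\alpha_1\Sigma\leq\Sigma'\leq\alpha_2\Sigma$ with $0<\alpha_1\leq\alpha_2<1$, then for every $a$,
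\begin{align*}
\gamma(a,\Sigma)\succeq\alpha_1^k\exp\Big(-k\,\frac{\alpha_2/\alpha_1-1}{1/\alpha_2-1}\Big)\gamma(a,\Sigma').
\end{align*}
\item If $H^{-1}\Sigma\leq\Sigma'\leq H\Sigma$ and $|a|_\Sigma,|a'|_\Sigma\leq H$, then $\gamma(a,\Sigma)\succeq c\,\gamma(a',\Sigma')$, where $c>0$ depends only on $H$.
\end{enumerate}
\end{lem}

\begin{proof}
Fix $W$ and $F$. Let $\bar a$ be the point of $W$ nearest to $a$ in the norm $|\cdot|_\Sigma$, and let $D=|\bar a-a|_\Sigma$. Then
\begin{align*}
\int_W|F|^2\gamma(a,\Sigma)=\frac{e^{-D^2}}{\pi^k\det\Sigma^\perp}\,\E|F(\bar a+\zeta)|^2.
\end{align*}
Here $\Sigma^\perp$ is the compression of $\Sigma$ to the $k$-dimensional space $W^\perp$, and $\zeta$ is a standard complex Gaussian vector in $(W,|\cdot|_\Sigma)$. Define $\bar a',D',\zeta'$ in the same way from $(a',\Sigma')$.

Suppose that $\alpha_1\Sigma\leq\Sigma'\leq\Sigma$. Then $\zeta$ has the law of $\zeta'$ plus an independent centered complex Gaussian vector. Since $F$ is holomorphic, the mean value property and Jensen's inequality give $\E|F(\bar a'+\zeta')|^2\leq\E|F(\bar a'+\zeta)|^2$.

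In orthonormal coordinates the monomials $\zeta^{\mathbf j}$ are orthogonal, with squared norms $\mathbf j!$. Hence, on holomorphic polynomials of degree at most $k$, differentiation along a vector $h$ has norm at most $\sqrt k|h|_\Sigma$. Translation by $h$ is the exponential of this operator. We conclude that
\begin{align}\label{eqn: ratio}
\int_W|F|^2\gamma(a',\Sigma')\leq\alpha_1^{-k}\exp\big(D^2-D'^2+2\sqrt k\,|\bar a'-\bar a|_\Sigma\big)\int_W|F|^2\gamma(a,\Sigma).
\end{align}

In case (a) we have $a'=a$, and
\begin{align*}
D^2+|\bar a'-\bar a|_\Sigma^2=|\bar a'-a|_\Sigma^2\leq\alpha_2D'^2\leq(\alpha_2/\alpha_1)D^2.
\end{align*}
The exponent in \eqref{eqn: ratio} is thus at most $-(1/\alpha_2-1)D^2+2D\sqrt{k(\alpha_2/\alpha_1-1)}$. Maximizing over $D$ proves (a).

For (b), note that the integrals \eqref{eqn: order} are the same for $\gamma(a',\Sigma')$ and for $\gamma(ta',t^2\Sigma')$, $t>0$, by homogeneity. We may therefore assume $H^{-2}\Sigma\leq\Sigma'\leq\Sigma$. Then $D,|\bar a|_\Sigma\leq H$ and $|\bar a'|_\Sigma\leq|a'|_{\Sigma'}\leq H^2$, so \eqref{eqn: ratio} proves (b).
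\end{proof}

Say that a list $\boldsymbol\mu$ of admissible densities is \emph{equivalent} to a random list $\boldsymbol\mu'$ of admissible densities if $\CK(\boldsymbol\mu,\boldsymbol\eta)=\E\,\CK(\boldsymbol\mu',\boldsymbol\eta)$ for every admissible list $\boldsymbol\eta$ of the complementary length. Each of the following operations produces an equivalent list.
\begin{enumerate}
\item[(S)] \emph{Splitting.} If $\mu,\mu'$ are admissible and $\mu\succeq c\mu'$ with $0<c<1$, replace $\mu$ by $\mu'$ with probability $c$, and by $(\mu-c\mu')/(1-c)$ otherwise.
\item[(C)] \emph{Conditioning.} Replace $\gamma(a,\Sigma+\Sigma')$ by $\gamma(a+\zeta,\Sigma)$, where $\zeta$ is a centered complex Gaussian vector with covariance $\Sigma'\geq0$.
\item[(U)] \emph{Rotation.} Given Gaussian rows with a common covariance, replace their means $a_l$ by $\sum_{l'}U_{ll'}a_{l'}$, where $U$ is unitary.
\end{enumerate}
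The first is multilinearity and the second is Fubini's theorem. For the third, the rotated rows have the same kernel, and they are again independent with the same covariance. All random choices below are made independently.

\subsection{Extracting exchangeable rows}
Let $\delta>0$ be a small constant, fixed below in terms of $K$ and $\rho$. Divide $\Z^d$ into cubes of side $\lfloor\delta^2b\rfloor$, called subcells. Group these into cubes $B_v$, $v\in\Z^d$, of $\ell^d$ subcells each, called cells. After rescaling by $b$, the probability weights $w(x/b)/c_b$ converge weakly to the density $w/\int w$. We can therefore fix $\ell=\ell(d,w,\delta)\geq2\delta^{-2}$ such that, for all large $b$,
\begin{align}\label{eqn: cell}
\frac1{|B_v|}\sum_{i,j\in B_v}s_{ij}\geq1-\delta.
\end{align}
We use only the cells indexed by a finite box $\CB\subset\Z^d$, and we take $L$ so large that they embed disjointly in $\Lambda$.

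Pick a site $i_v\in B_v$ and put $\gamma_v=\gamma(0,\Sigma_{i_v})$. By \eqref{eqn: comparable} and Lemma \ref{lem: comparison}(b), there is $C_1\geq1$ with $\gamma_{v'}\preceq C_1\gamma_v$ for all neighbors $v,v'$. Put $J=1/(4dC_1)$. Consider the walk on $\CB$ which, from $v$, moves to each neighbor with probability $J$ and stops with probability $\kappa_v=1-J\deg v$. Let $P(v,v')$ be the probability that the walk started at $v$ stops at $v'$, and define
\begin{align}\label{eqn: tau}
\tau_v=\sum_{v'\in\CB}P(v,v')\gamma_{v'}.
\end{align}
The walk makes $l$ steps with probability at most $(2C_1)^{-l}$, and $\kappa_v\geq1/2$. Hence
\begin{align}\label{eqn: tau bounds}
\tfrac12\gamma_v\preceq\tau_v\preceq2\gamma_v.
\end{align}

A row with law $\tau_v$ is a centered row attached to a random cell. The actual rows cannot be compared with $\tau_v$ uniformly in $b$, because $|ze_i|_{\Sigma_i}^2$ is of order $|z|^2b^d$. We get around this by forming combinations of rows in which the shift almost cancels. This is where the assumption $\rho<1$ is needed.

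\begin{lem}\label{lem: extraction}
For every $p>0$ and $\nu_0\geq1$ there is $b_0$, independent of $\CB$ and $L$, such that the following holds for $b\geq b_0$ and $z\in\D_\rho$. For every $v\in\CB$ and every set $I_0$ of at most four sites, the list $(\gamma(ze_i,\Sigma_i))_{i\in B_v\setminus I_0}$ is equivalent to a random list which, with probability at least $1-p$, contains at least $\nu_0$ copies of $\tau_v$.
\end{lem}

\begin{proof}
\emph{Step 1: a common covariance in each subcell.} Pick a site $i_x$ in each subcell $x\subset B_v$, and put $\bar\Sigma_x=(1-\delta)e^{-K\delta^2}\Sigma_{i_x}$. For $i\in x$ we have $\alpha_1\Sigma_i\leq\bar\Sigma_x\leq\alpha_2\Sigma_i$, with $\alpha_1=(1-\delta)e^{-2K\delta^2}$ and $\alpha_2=1-\delta$. Lemma \ref{lem: comparison}(a) gives
\begin{align*}
\gamma(ze_i,\Sigma_i)\succeq(1-C_0\delta)\,\gamma(ze_i,\bar\Sigma_x),
\end{align*}
where $C_0$ depends only on $K$. Apply (S) to every row of the list. Let $B'$ be the set of sites $i$ whose row has become $\gamma(ze_i,\bar\Sigma_x)$. With probability tending to one as $b\to\infty$, the set $B'$ contains a fraction at least $1-2C_0\delta$ of every subcell. If it does not, we stop.

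\emph{Step 2: combinations with small mean.} Apply (C) to the rows in $B'$, revealing a fraction $1-\delta$ of their variance in the columns $B'$ and nothing in the other columns. The rows from $x$ now have a common covariance $\Sigma'_x$, with $\delta\bar\Sigma_x\leq\Sigma'_x\leq\bar\Sigma_x$. The means are the rows of the square matrix $T=zI-X$, indexed by $B'$ and extended by zero to the other columns. Here $X$ has independent centered Gaussian entries with variances between $(1-\delta)\alpha_1s_{ij}$ and $s_{ij}$.

These variances are all comparable to $b^{-d}$, and hence to $1/|B'|$. By \eqref{eqn: cell} and the symmetry of $(s_{ij})$, the spectral radius of the variance matrix of $X$ is at least
\begin{align*}
(1-\delta)\alpha_1\frac1{|B'|}\sum_{i,j\in B'}s_{ij}\geq(1-\delta)\alpha_1(1-\delta-4C_0\delta).
\end{align*}
We fix $\delta$ so that this exceeds $(1+\rho^2)/2$.

Let $q$ be a constant, chosen in Step 3. By \eqref{eqn: small singular values}, with probability tending to one $T$ has at least $q\ell^d$ singular values below $b^{-d/2}$. If it does not, we stop. Otherwise there is a space of dimension $q\ell^d$ of row vectors $\chi$ with $\|\chi T\|_2\leq b^{-d/2}\|\chi\|_2$. Write $\chi_x$ for the restriction of $\chi$ to $x\cap B'$. Choose unit vectors $\chi^1,\ldots,\chi^q$ in this space, measurably and one at a time, so that $\chi^l_x\perp\chi^{l'}_x$ for all $x$ and all $l\neq l'$. Each choice is subject to fewer than $q\ell^d$ linear conditions, so this is possible.

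In each subcell we can now find an orthonormal basis $(g^l_x)_l$ of $\C^{x\cap B'}$ with $\chi^l_x=\|\chi^l_x\|_2\,g^l_x$ for $l\leq q$. Apply (U) in each subcell with this basis. The list then contains $q$ disjoint groups of $\ell^d$ rows. The $l$th group is $(\gamma(g^l_xT,\Sigma'_x))_x$.

\emph{Step 3: one trial for each group.} By \eqref{eqn: comparable}, a fixed multiple $\Sigma_*$ of $\Sigma_{i_v}$ satisfies $c\Sigma'_x\leq\Sigma_*\leq\frac12\Sigma'_x$ for all $x$. By Lemma \ref{lem: comparison}(a) and (S), each row of a group acquires the covariance $\Sigma_*$, keeping its mean, with probability bounded below.

Suppose this happens for all the rows of the $l$th group. Apply (U) to them, with a unitary matrix whose first row is $(\|\chi^l_x\|_2)_x$. One of the resulting rows is $\gamma(\chi^lT,\Sigma_*)$. Its mean is supported in $B_v$, where the diagonal entries of $\Sigma_*$ are at least $cb^{-d}$. Hence $|\chi^lT|_{\Sigma_*}\leq C$. Lemma \ref{lem: comparison}(b) and \eqref{eqn: tau bounds} now give $\gamma(\chi^lT,\Sigma_*)\succeq c\tau_v$, and we apply (S) once more.

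Thus each group independently yields a copy of $\tau_v$ with probability at least some $c_1>0$, which depends neither on $q$ nor on $b$. Choose $q$ so that $q$ such trials give at least $\nu_0$ successes with probability at least $1-p/2$. Then choose $b_0$ so that the probability of stopping in Steps 1 and 2 is at most $p/2$.
\end{proof}

\subsection{Hiding one particle}
Let $\CE$ be a random element which determines independent nonnegative integers $\nu_v$, $v\in\CB$. Given $\CE$, start $\nu_v$ particles at each $v$ and one extra particle at $u$. Let them perform independent copies of the walk defined before \eqref{eqn: tau}. Let $N^u=(N^u_v)_{v\in\CB}$ record how many particles stop at each site.

\begin{lem}\label{lem: hiding}
For every $\beta>0$ there are $p>0$ and $\nu_0$, depending only on $d,J,\beta$, with the following property. Suppose that $\Pb(\nu_v<\nu_0)\leq p$ for all $v$, and that $\nu_{u'}\geq1$ almost surely. Then every measurable function $\Psi$ with values in $[0,1]$ satisfies
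\begin{align*}
\E\,\Psi(\CE,N^u)\leq\Big(f_{\CB,\beta}(u,u')^{-2}\,\E\,\Psi(\CE,N^{u'})\Big)^\theta.
\end{align*}
\end{lem}

\begin{proof}
We use the Gaussian representation of random walks, in the spirit of \cite{BFS}. Let $\mathcal A$ be the adjacency matrix of $\CB$, so that $P(v,v')=(I-J\mathcal A)^{-1}_{vv'}\kappa_{v'}$. Let $\varphi$ be the centered complex Gaussian field with covariance $(I-J\mathcal A)^{-1}$. By Wick's formula, for a deterministic initial configuration $\nu$ the final configuration equals $N$ with probability
\begin{align*}
\prod_v\frac{\kappa_v^{N_v}}{N_v!}\cdot\E\prod_v\varphi_v^{\nu_v}\bar\varphi_v^{N_v}.
\end{align*}
Substitute $\varphi_v=\sqrt{t_v}\,e^{\mathrm i\omega_v}$. This probability becomes $\int\pi_\nu(t,N)\,dt$, where
\begin{align}\label{eqn: joint law}
\pi_\nu(t,N)=\det(I-J\mathcal A)\,Z_t(\nu-N)\prod_v\frac{\kappa_v^{N_v}}{N_v!}\,t_v^{(\nu_v+N_v)/2}e^{-t_v}.
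\end{align}
Here $Z_t$ is the rotator partition function with couplings $\beta_{\{v,v'\}}=2J\sqrt{t_vt_{v'}}$. Since $Z_t\geq0$, the function $\pi_\nu$ is a joint probability density for $(t,N)$.

Let $f_t$ denote $f(u,u')$ for these couplings. Apply (R2) with $\sigma=\nu+e_u-N$ and $\sigma'=e_{u'}-e_u$. The powers of $t$ in \eqref{eqn: joint law} match, and we get
\begin{align*}
f_t^2\,\pi_{\nu+e_u}^2\leq\pi_{\nu+e_{u'}}\,\pi_{\nu+2e_u-e_{u'}}.
\end{align*}
The last factor is a probability density, because $\nu_{u'}\geq1$. Let $\E^u$ denote expectation when we first sample $\CE$ and then sample $(t,N)$ from $\pi_{\nu+e_u}$. The Cauchy--Schwarz inequality gives $\E^u[f_t\sqrt\Psi]\leq(\E^{u'}\Psi)^{1/2}$.

Put $s=1/(4d)$, so that $2\theta=s/(1+s)$. Since $\Psi\leq\Psi^\theta=(f_t\sqrt\Psi)^{2\theta}f_t^{-2\theta}$, H\"older's inequality yields
\begin{align*}
\E^u\Psi\leq(\E^{u'}\Psi)^\theta\,(\E^uf_t^{-s})^{2\theta/s}.
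\end{align*}
It remains to prove that
\begin{align}\label{eqn: negative moment}
\E^uf_t^{-s}\leq f_{\CB,\beta}(u,u')^{-s}.
\end{align}

Expand the interaction in \eqref{eqn: joint law} in powers of $\varphi_v\bar\varphi_{v'}$. Only monomials with equal powers of $\varphi_v$ and $\bar\varphi_v$ survive the angular integration. Hence the $t$-marginal of $\pi_\nu$ is a mixture of products of Gamma laws, with shape at least $\nu_v+1$ at $v$. By the monotonicity in (R1), we may therefore replace $t$ in \eqref{eqn: negative moment} by independent variables $t_v$ which, given $\nu_v$, have the Gamma law of shape $\nu_v+1$. If $\nu_0$ is large in terms of $p,J,\beta$, then
\begin{align*}
\Pb(t_v\leq x)\leq px+\frac{x^{\nu_0+1}}{(\nu_0+1)!}\leq2px\qquad\text{for }0\leq x\leq\beta/J.
\end{align*}

Realize $t_v$ as the maximum of $2d$ independent variables with distribution function $\Pb(t_v\leq x)^{1/(2d)}$. Assign a different one of them, $t_{v,e}$, to each edge $e$ at $v$. The couplings $\beta'_e=2J\min(t_{v,e},t_{v',e})$, for $e=\{v,v'\}$, are independent and do not exceed $2J\sqrt{t_vt_{v'}}$. They satisfy $\Pb(\beta'_e\leq x)\leq2(px/J)^{2s}$ for $x\leq2\beta$. Thus $\E[(\beta'_e)^{-s};\beta'_e<2\beta]$ tends to zero with $p$, and Lemma \ref{lem: random couplings} gives \eqref{eqn: negative moment}.
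\end{proof}

\subsection{Proof of Proposition \ref{prop: move}}
Take $\beta$ from Theorem \ref{thm: rotator}, then $p,\nu_0$ from Lemma \ref{lem: hiding}, and then $b_0$ from Lemma \ref{lem: extraction}. None of these depends on $r$, $\CB$ or $L$. After a translation, $i\in B_{u'}$ and $j\in B_u$, where $u'=0$ and $|u|\leq r$. By Theorem \ref{thm: rotator}, we can choose the box $\CB$, depending on $r$, so that $f_{\CB,\beta}(u,u')^{-2}\leq Cr^\epsilon$. Choose $L_0(r)$ so that its cells embed in $\Lambda$.

Pick a site $i'\in B_{u'}$ outside $I\cup I'$, and put $I_0=I\cup I'\cup\{i'\}$. Let $\boldsymbol\mu$ be the list of laws of the rows outside $I_0$. The space $V_I$ is the kernel of these rows together with $y_{i'}$ and $y_j$. The space $V_{I'}$ is their kernel together with $y_{i'}$ and $y_i$. By Lemma \ref{lem: comparison}(b) and \eqref{eqn: tau bounds},
\begin{align*}
C_b^{-1}\tau_v\preceq\gamma(ze_l,\Sigma_l)\preceq C_b\tau_v\qquad\text{for }l\in B_v.
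\end{align*}
We use this crude bound only for the two distinguished rows. Lemma \ref{lem: positivity} gives
\begin{align}\label{eqn: two sides}
\Pb(V_I\in E)\leq C_b^2\,\CK(\boldsymbol\mu,\tau_{u'},\tau_u)(E),\qquad
\CK(\boldsymbol\mu,\tau_{u'},\tau_{u'})(E)\leq C_b^2\,\Pb(V_{I'}\in E).
\end{align}

Apply Lemma \ref{lem: extraction} independently in all cells $B_v$, $v\in\CB$, and let $\CE$ record all the random choices. The list $(\boldsymbol\mu,\tau_{u'})$ is then equivalent to a list made of $\nu_v$ copies of each $\tau_v$ and a remaining admissible list $\boldsymbol\eta(\CE)$. The $\nu_v$ satisfy the assumptions of Lemma \ref{lem: hiding}. For a configuration $N$ of $1+\sum_v\nu_v$ particles, let $\boldsymbol\gamma^N$ be the list with $N_v$ copies of each $\gamma_v$, and put
\begin{align*}
\Psi(\CE,N)=\CK(\boldsymbol\eta(\CE),\boldsymbol\gamma^N)(E).
\end{align*}
By Lemma \ref{lem: positivity}, $0\leq\Psi\leq1$. By \eqref{eqn: tau} and multilinearity, $\CK(\boldsymbol\mu,\tau_{u'},\tau_v)(E)=\E\,\Psi(\CE,N^v)$ for every $v\in\CB$. Now \eqref{eqn: move} follows from \eqref{eqn: two sides} and Lemma \ref{lem: hiding}. This completes the proof of Theorem \ref{thm: main}. \qed

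\appendix
\section{}\label{app: rotator}

We first verify (R1) and (R2) by Ginibre's duplication \cite{Gin}. Write two copies of the angles as $\omega+\omega'$ and $\omega-\omega'$; this substitution preserves Haar measure. The product of the two Gibbs weights is
\begin{align*}
\exp\Big(2\sum_e\beta_e\cos(\nabla_e\omega)\cos(\nabla_e\omega')\Big)=\sum_lc_lF_l(\omega)F_l(\omega'),
\end{align*}
where $\nabla_e\omega=\omega_v-\omega_{v'}$ for $e=\{v,v'\}$. The functions $F_l$ are real and even, and the $c_l$ are monomials in the couplings with positive coefficients. Hence
\begin{align*}
Z(\sigma)Z(\sigma')=\sum_lc_l\hat F_l(\sigma+\sigma')\hat F_l(\sigma-\sigma'),\qquad Z(\sigma)Z(0)=\sum_lc_l\hat F_l(\sigma)^2,
\end{align*}
and the Cauchy--Schwarz inequality gives (R2). In the same way,
\begin{align*}
Z(0)^2\,\frac{\partial f(u,u')}{\partial\beta_e}=2\sum_lc_l\Big(\int F_l(\omega)\sin(\omega_u-\omega_{u'})\sin(\nabla_e\omega)\prod_v\frac{d\omega_v}{2\pi}\Big)^2.
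\end{align*}
For the last claim in (R1), fix $\omega_v=0$ and let $\langle\cdot\rangle$ denote the Gibbs average. The same computation gives $\langle\cos\omega_u\cos\omega_{u'}\rangle\geq f(u,v)f(v,u')$. Expanding the weight in sines and cosines gives $\langle\sin\omega_u\sin\omega_{u'}\rangle\geq0$. Adding these inequalities proves the claim.

The next lemma says that rare weak couplings are harmless. Dario and Garban \cite{DG} proved related lower bounds for averaged correlations by means of Wells' inequality. We need a negative moment, and we use a differential inequality of the kind introduced in \cite{AG}.

\begin{lem}\label{lem: random couplings}
For $\beta>0$ and $0<s\leq1$ there is $p_0=p_0(\beta,s)>0$ with the following property. If the couplings are independent and positive, and $\E[\beta_e^{-s};\beta_e<2\beta]\leq p_0$ for all $e$, then $\E f(u,u')^{-s}\leq f_{\CB,\beta}(u,u')^{-s}$ for all $\CB,u,u'$.
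\end{lem}

\begin{proof}
Constants depend only on $\beta$. Fix all couplings except that of $e=\{a,a'\}$, and write $f_x$ for the correlation when $\beta_e=x$. Let $0<x<y\leq2\beta$. Applying (R3) with $U=e\cup\{u'\}$, and then with $U=e$, we get
\begin{align*}
f_y(u,u')\leq f_x(u,u')+\sum_{v,v'\in e}f_x(u,v)f_x(v',u')\leq f_x(u,u')\Big(1+\frac4{f_x(a,a')}\Big).
\end{align*}
The last step uses (R1). Comparison with the graph consisting of the single edge $e$ shows that $f_x(a,a')\geq cx$. From now on we omit the arguments $(u,u')$. We have shown that $f_y\leq Cf_x/x$.

As $\beta_e$ ranges over $[0,2\beta]$, the partition function $Z(0)$ changes by a factor of at most $e^{2\beta}$. So (R1) gives $\partial_xf_x\leq e^{4\beta}\partial_yf_y$, and therefore $f_y-f_x\leq C\partial_yf_y$. Consequently,
\begin{align}\label{eqn: one edge}
f_x^{-s}-f_y^{-s}\leq f_x^{-s}\,\frac{f_y-f_x}{f_y}\leq Cx^{-s}f_y^{-s-1}\partial_yf_y.
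\end{align}
The resulting bound is trivially true for $x\geq y$ as well.

By monotone convergence we may assume that the couplings are bounded away from zero. Let $\mu_e$ be the law of $\beta_e$ restricted to $(0,2\beta)$. Its mass satisfies $|\mu_e|\leq(2\beta)^sp_0\leq1/2$ for small $p_0$. For $h\in[0,1]$ put $y=(1+h)\beta$, and let $\Phi(h)$ be the expectation of $f^{-s}$ for independent couplings with laws $h\mu_e+(1-h|\mu_e|)\delta_y$. By \eqref{eqn: one edge},
\begin{align*}
\Phi'(h)&=\sum_e\E\Big[\int(f_x^{-s}-f_y^{-s})\,\mu_e(dx)-(1-h|\mu_e|)\,s\beta f_y^{-s-1}\partial_yf_y\Big]\\
&\leq(Cp_0-s\beta/2)\sum_e\E\big[f_y^{-s-1}\partial_yf_y\big].
\end{align*}
This is nonpositive for small $p_0$. Hence $\E f^{-s}\leq\Phi(1)\leq\Phi(0)=f_{\CB,\beta}^{-s}$.
\end{proof}

\section{}\label{app: quoted}

We state the three remaining results which were used without proof. In the first, the limit exists by (R1).

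\begin{thm}[\cite{FS} for $d=2$; \cite{FSS} and, for free boundary conditions, \cite{GSp} for $d\geq3$]\label{thm: rotator}
Let $\epsilon>0$ if $d=2$, and let $\epsilon=0$ if $d\geq3$. There are $\beta,c>0$ such that, for all $u,u'\in\Z^d$,
\begin{align*}
\lim_{\CB\uparrow\Z^d}f_{\CB,\beta}(u,u')\geq c\,(1+|u-u'|)^{-\epsilon/2}.
\end{align*}
\end{thm}

The second is a weak form of the local law for the Hermitization of a matrix with comparable variances.

\begin{thm}[{\cite[Sections 3 and 5]{AEK}}]
Let $X$ be an $n_0\times n_0$ matrix with independent centered complex Gaussian entries whose variances lie in $[H^{-1}/n_0,H/n_0]$. Suppose the spectral radius of its variance matrix is at least $|z|^2+H^{-1}$. Let $\sigma_l$ be the singular values of $zI-X$. There is $C=C(H)$ such that, with probability tending to one as $n_0\to\infty$, uniformly in $z$ and in the variances,
\begin{align*}
C^{-1}\leq\frac1{n_0}\sum_l\frac{\eta}{\sigma_l^2+\eta^2}\leq C\qquad\text{for all }\eta\in[n_0^{-3/4},1].
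\end{align*}
\end{thm}

Put $\eta_0=n_0^{-3/4}$. The upper bound allows at most $2Cn_0\eta$ singular values below any $\eta\geq\eta_0$. So at $\eta=\eta_0$ those above $C'\eta_0$ contribute $O(1/C')$ to the average. For a large constant $C'$, the lower bound then gives
\begin{align}\label{eqn: small singular values}
\#\{l:\sigma_l\leq C'n_0^{-3/4}\}\geq c\,n_0^{1/4}.
\end{align}

\begin{lem}[{\cite[Chapter III.H.1]{BH}}]\label{lem: hyperbolic}
There is an absolute constant $C$ with the following properties. For every geodesic triangle in $\mathbb H^3$, some point lies within distance $C$ of all three sides. Every point of a geodesic segment lies within distance $C\log(2+l)$ of any curve of length at most $l$ with the same endpoints.
\end{lem}

\end{document}
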